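\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
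\newcommand{\e}{\mathrm{e}}

\title[Nonuniqueness of blowdowns]{Nonuniqueness of blowdowns for closed ancient mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth, closed, embedded ancient mean curvature flow of finite entropy with a continuum of pairwise non-congruent tangent flows at $-\infty$. Each of them has multiplicity one and only two singular points. Thus Simon's uniqueness theorem for blowdowns with isolated singularities does not extend from minimal submanifolds to mean curvature flow. In a second example, the multiplicity and the codimension of the blowdown depend on the sequence of rescalings.
\end{abstract}

\maketitle

\section{Introduction}

We show that a closed ancient mean curvature flow (MCF) can have many different blowdowns. A blowdown, or tangent flow at $-\infty$, of $M_t$ is a limit of the flows $c_i^{-1}M_{c_i^2t}$ with $c_i\to\infty$. If the entropy is finite, then blowdowns exist and are self-similar by Huisken's monotonicity formula, \cite{H}. We identify a blowdown with its time $-1$ slice, which is a possibly singular shrinker. Whether it depends on the sequence $c_i$ is the first question in a classification of ancient flows. It is the large scale form of the uniqueness problem for blowups.

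\begin{Thm}\label{t:main}
There is a family $\Sigma_s\subset\RR^{49}$, $0\le s\le\frac1{12}$, of pairwise non-congruent compact five-dimensional shrinkers so that:
\begin{enumerate}
\item Each $\Sigma_s$ is smooth and embedded away from two points, where it has a tangent cone with smooth cross-section. If $s>0$, then $\Sigma_s$ has multiplicity one.
\item Given $0\le s_-<s_+\le\frac1{12}$, there is a smooth MCF $M_t$, $t\le-1$, of embedded five-dimensional tori, with finite entropy, whose blowdowns are exactly the $\Sigma_s$ with $s_-\le s\le s_+$.
\end{enumerate}
\end{Thm}

A static flow cannot behave in this way. If one tangent cone at infinity of a minimal submanifold has multiplicity one and isolated singularities, then it is the only one by Simon, \cite{S1}, \cite{S2}; cf. \cite{AA}.

For MCF, uniqueness of multiplicity one blowups was proven by Schulze for smooth closed shrinkers, \cite{Sc}, and by Colding and Minicozzi for cylinders, first for hypersurfaces, \cite{CM1}, and then in all codimension, \cite{CM2}. It was proven for asymptotically conical shrinkers in \cite{ChS}, \cite{LZ}. Recent preprints treat certain minimal cones, \cite{FH}, and all first time singularities of closed embedded surfaces in $\RR^3$, \cite{O}, where multiplicity one is due to Bamler and Kleiner, \cite{BK}. The arguments for closed shrinkers and cylinders rest on \L ojasiewicz inequalities, which do not see the direction of time and apply to blowdowns as well; see, e.g., \cite{ChM}, \cite{CM3}. Theorem \ref{t:main} shows that, for blowdowns, Schulze's theorem fails once the shrinker is allowed two conical points.

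The classical counterexamples to uniqueness for related equations rely on the freedom to choose non-analytic data, such as the target of a harmonic map, \cite{W}, \cite{T}, or a metric with a lower Ricci bound, \cite{CN}. There is no such freedom here. We know of no earlier example where the flow is closed, or where a blowdown has multiplicity one and isolated singularities.

The construction does not give a non-unique blowup at a finite time singularity, and we do not settle that question. It uses that the Gaussian area approaches its limit from below.

\subsection{Key difficulties}

Rescaled MCF is the gradient flow of an analytic functional. Near a smooth closed shrinker, it therefore has finite length. To escape this, the flow must degenerate as $t\to-\infty$, and the degeneration must produce oscillation that no analytic function has. We get this from small necks on unstable minimal cones. The Morse index then tends to infinity, so the flow must be steered past infinitely many places where the linearized operator has a kernel.

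The other difficulty is the range of speeds. If the necks have size $\lambda$, then the force that moves the parameter $s$ has size $\lambda^7$. Left alone, the necks change size at a rate comparable to one, and the total motion of $s$ is finite. The necks must be held almost fixed for times of order $\lambda^{-7}$.

\subsection{Applications}

The shrinker $\Sigma_0$ has multiplicity $289$ and spans a subspace of dimension $41$, while $\Sigma_s$ spans $\RR^{49}$ for $s>0$. Taking $s_-=0$ gives:

\begin{Cor}\label{c:mult}
There is a closed embedded ancient MCF of finite entropy with two blowdowns that have different multiplicities and span subspaces of different dimensions.
\end{Cor}

At a cylinder, a small change in the Gaussian area $F$ forces a small change in the rescaled flow. This effective uniqueness is what controls the singular set in \cite{CM2}. It fails for general shrinkers, already on finite time intervals:

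\begin{Cor}\label{c:eff}
Fix $s_-<s_+$. There are smooth closed embedded MCFs $M^i_t$, $-1\le t\le t_i<0$, with uniformly bounded entropy, so that $M^i_{-1}\to\Sigma_{s_-}$ and $M^i_{t_i}/\sqrt{-t_i}\to\Sigma_{s_+}$ as varifolds, while the total variation of $F(M^i_t/\sqrt{-t})$ tends to zero.
\end{Cor}

\subsection{Overview of the key steps}

The flow will lie in shrinking spheres, so we really construct an ancient MCF in $\bS^{48}$ that has bounded area and no backward limit.

We start from a family of flat minimal four-tori depending on $s$. The shrinker $\Sigma_s$ consists of ten rotated suspensions of such a torus, meeting at two poles. Joining them by Lagrangian catenoid type necks of size $\lambda\sim\e^{-\sigma}$ gives a smooth submanifold whose area is smaller by $c_0\lambda^7$. The cone over the torus has two unstable modes, with strengths $\kappa_1(s)$ and $\kappa_2(s)$, and $\kappa_1'>0>\kappa_2'$. If these modes are excited with amplitudes $z_1,z_2$, then the area is, up to a constant, roughly
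\begin{align}\label{e:toy}
-c_0\,\e^{-7\sigma}+\frac12\sum_{i=1}^2\big(\mu_{j_i}(\sigma)-\kappa_i(s)\big)\,z_i^2\,.
\end{align}
The $\mu_j$ are an infinite family of decreasing functions; see Proposition \ref{p:spec}. We call the curves $\mu_j(\sigma)=\kappa_i(s)$ \emph{walls}.

Going backward in time, the flow increases \eqref{e:toy}, so the necks tend to shrink. On a wall, $z_i^2$ acts as a Lagrange multiplier and can stop this. The flow then slides along the wall, in the direction where $\kappa_i$ decreases. Hence, $s$ decreases on walls of type $1$ and increases on walls of type $2$, while $\sigma$ increases on both. Near a point where two walls cross, the flow can either continue or switch walls. Proposition \ref{p:path} uses this to build an approximate solution that moves back and forth forever.

Going backward in time, each eigenvalue that passes through zero goes from stable to unstable. This is the direction that gives a free parameter rather than an obstruction, and it is why the linearized flow has a right inverse; see Proposition \ref{p:lin}. The inverse loses a fixed power of $\lambda$. Since the approximate solution is accurate to any power, it can be corrected to an exact one.

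Several ingredients are classical. The reduction to curves is that of Hsiang and Lawson, \cite{HL}, and families of flat minimal tori go back to \cite{Br}. The neck is the curve of the Lagrangian catenoid, \cite{HaL}; chains of such necks over a minimal submanifold appear in the spiral products of Li and Zhang, \cite{LiZ}. Hsiang used oscillation about unstable cones to produce infinitely many minimal spheres, \cite{Hs}. The iteration for slow manifolds is standard in singular perturbation theory; cf. \cite{N}.

\section{Flows with torus symmetry}\label{s:sym}

In this section, we reduce the problem to a flow of curves and define the $\Sigma_s$. Set
\begin{gather*}
k_1=(26,0,0,0)\,,\quad k_2=(0,26,0,0)\,,\quad k_3=(7,7,17,0)\,,\\
k_4=(7,7,0,17)\,,\quad k_5=(0,0,13,13)\,.
\end{gather*}
For $\theta\in\RR^4$, let $g_j(\theta)$ be the tensor product of the vectors $(\cos k_{ji}\theta_i,\sin k_{ji}\theta_i)$ over those $i$ with $k_{ji}\ne0$. The $g_j$ are unit vectors in spaces of dimensions $2,2,8,8,4$. We let $\theta$ range over the torus $\mathbf T$ obtained by dividing by their common periods. For $(X,y)\in\CC^5\times\RR$, define
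\begin{align*}
\iota(X,y,\theta)=(X_1g_1(\theta),\dots,X_5g_5(\theta),y)\in\CC^{24}\times\RR=\RR^{49}\,.
\end{align*}
With $\varepsilon=\frac{98}{169}$, define quadratic forms
\begin{align*}
a_1&=4|X_1|^2+\tfrac\varepsilon2(|X_3|^2+|X_4|^2)\,,& a_3&=(4-\varepsilon)|X_3|^2+2|X_5|^2\,,\\
a_2&=4|X_2|^2+\tfrac\varepsilon2(|X_3|^2+|X_4|^2)\,,& a_4&=(4-\varepsilon)|X_4|^2+2|X_5|^2\,,
\end{align*}
and set $V=\sqrt{a_1a_2a_3a_4}$. Each $a_i$ is a constant multiple of $\sum_jk_{ji}^2|X_j|^2$, and $\sum a_i=4|X|^2$.

Let $\gamma$ be a closed immersed curve in the unit sphere $\bS^{10}\subset\CC^5\times\RR$, with $V>0$ on $\gamma$ and geodesic curvature vector $\vec k$. Set $\vec H=\vec k-(\nabla\log V)^\perp$, where $\perp$ is the projection to the normal space of $\gamma$ in $\bS^{10}$. This is the negative gradient of the weighted length $\int V|\gamma'|$.

\begin{Lem}\label{l:red}
If $\gamma_\tau$, $\tau\ge0$, satisfies
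\begin{align}\label{e:flow}
(\partial_\tau\gamma)^\perp=-\vec H\,,
\end{align}
then $M_t=\sqrt{-10\,t}\;\iota(\gamma_\tau\times\mathbf T)$, with $\tau=\frac1{10}\log(-t)$, is a MCF for $t\le-1$.
\end{Lem}

\begin{proof}
The induced metric on $\gamma\times\mathbf T$ is $|d\gamma|^2+\sum_{i,j}k_{ji}^2|X_j|^2d\theta_i^2$, so its volume form is a constant times $V|\gamma'|$. Since $\partial_{\theta_i}^2g_j=-k_{ji}^2g_j$,
\begin{align*}
\Delta\,\iota(\gamma,\theta)=\iota\left(\frac1{V|\gamma'|}\Big(\frac{V\gamma'}{|\gamma'|}\Big)'-\nabla^{\RR^{11}}\log V,\ \theta\right)=\iota(\vec H-5\gamma,\theta)\,.
\end{align*}
The last equality used that $V$ is homogeneous of degree four. The term $-5\gamma$ accounts for the factor $\sqrt{-10t}$, and $\vec H$ for the motion in $\tau$.
\end{proof}

From now on, a dot is a derivative in $\tau$. Note that $\tau\to+\infty$ is the far past and that \eqref{e:flow} increases the weighted length.

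\subsection{A family of minimal tori}

For $0\le s\le\frac1{10}$, define $x=x(s)=(x_1,x_1,x_3,x_3,s)\in\RR^5$, with $x_1,x_3>0$, by
\begin{align*}
x_3^2=\frac{1-2s^2}{4-\varepsilon}\,,\qquad x_1^2=\frac{1-\varepsilon x_3^2}4\,.
\end{align*}
Then every $a_i(x)=1$. Thus $|x|=1$ and, by the arithmetic-geometric mean inequality, $V$ takes its maximum on the unit sphere at $x$. Let $\kappa(\xi)=2\sum_ia_i(x,\xi)^2$ for $\xi\in x^\perp\subset\RR^5$, where $a_i(\cdot,\cdot)$ is the bilinear form. Since $\sum(a_i-1)=0$ on the unit sphere, for $\xi\in\CC\otimes x^\perp$ we get
\begin{align}\label{e:V}
V\left(\frac{x+\xi}{|x+\xi|}\right)=1-\tfrac12\,\kappa(\re\xi)+\text{terms of degree at least three}.
\end{align}
The form $\kappa$ has an orthonormal eigenbasis, smooth in $s$, consisting of
\begin{align*}
e_1=\tfrac1{\sqrt2}(1,-1,0,0,0)\,,\qquad e_2=\tfrac1{\sqrt2}(0,0,1,-1,0)\,,\qquad e_4=x'/|x'|\,,
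\end{align*}
and one more vector $e_3$. The eigenvalues are $\kappa_4=0$ and
\begin{align*}
\kappa_1&=32\,x_1^2=8-\tfrac{8\varepsilon}{4-\varepsilon}(1-2s^2)&&\in[6.64,6.68]\,,\\
\kappa_2&=2(4-\varepsilon)^2x_3^2=2(4-\varepsilon)(1-2s^2)&&\in[6.70,6.85]\,,\\
\kappa_3&=8\big(8x_1^2+\tfrac{\varepsilon^2}2x_3^2-1\big)=8-4\varepsilon(1-2s^2)&&\in[5.68,5.73]\,.
\end{align*}
Below, we only use that $0<\kappa_3<5.9$, that $\kappa_1,\kappa_2$ lie in $(6.5,7)$, and that $\kappa_1'$ and $-\kappa_2'$ are positive multiples of $s$. Exchanging $X_1$ with $X_2$, or $X_3$ with $X_4$, preserves $V$ and $x$. These two symmetries change the sign of $e_1$ and $e_2$, respectively, and fix the other $e_j$.

Let $\Gamma_s\subset\bS^{10}$ be the union of the ten meridians
\begin{align*}
\big(\e^{k\pi\mathrm i/5}\sqrt{1-y^2}\;x(s),\ y\big)\,,\qquad |y|\le1\,,\quad k=0,\dots,9\,,
\end{align*}
and let $\Sigma_s$ be the varifold $\sqrt{10}\,\iota(\Gamma_s\times\mathbf T)$. The meridians have $\vec H=0$ and the two poles are removable, so $\Sigma_s$ is a shrinker.

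\begin{Lem}\label{l:emb}
The $\Sigma_s$ are pairwise non-congruent and satisfy (1) in Theorem \ref{t:main}. The multiplicity and span are as stated before Corollary \ref{c:mult}. Moreover, if $\gamma$ is a simple closed curve on which all $X_j\ne0$ and all $\re(X_j/X_1)>0$, then $\iota$ embeds $\gamma\times\mathbf T$.
\end{Lem}

\begin{proof}
Suppose that $\iota(X,y,\theta)=\iota(\tilde X,\tilde y,\tilde\theta)$, where both points satisfy the conditions on the $X_j$. Then $g_j(\tilde\theta)=\pm g_j(\theta)$ and $\tilde X_j=\pm X_j$, and the sign is the same for all $j$. Put $\Delta=\tilde\theta-\theta$. The equation for $g_3$ gives $7\Delta_1\in\pi\ZZ$. Hence $26\Delta_1$ is not an odd multiple of $\pi$, and the sign for $g_1$ is $+$. This gives the last claim, and it shows that $\Sigma_s$ is embedded away from the poles when $s>0$.

The same argument applies to $g_1,\dots,g_4$ when $s=0$. Their common periods have $17\Delta_3,17\Delta_4\in\pi\ZZ$, while those of $g_1,\dots,g_5$ have $\Delta_3,\Delta_4\in\pi\ZZ$; the parity conditions are the same. Thus $\Sigma_0$ has multiplicity $17^2$.

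Finally, the matrix of second moments of $\Sigma_s$ is diagonal. On the block containing $X_jg_j$, it is a fixed constant times $x_j^2/\dim g_j$. Its smallest eigenvalue is the one for $j=5$, and this determines $s$. It also gives the spans.
\end{proof}

\section{Jacobi fields on a zigzag}\label{s:jac}

We will smooth $\Gamma_s$ to a closed curve that runs back and forth between the poles. The main results of this section are an expansion of the weighted length near this curve, Proposition \ref{p:exp}, and a description of its Jacobi fields, Proposition \ref{p:spec}.

All curves will be invariant under
\begin{align}\label{e:refl}
(X,y)\mapsto(\e^{\pi\mathrm i/5}\bar X,y)\quad\text{and}\quad(X,y)\mapsto(\bar X,-y)\,,
\end{align}
both of which reverse the orientation of the curve. A closed curve then consists of twenty congruent arcs, and $\cA$ will denote the weighted length of one of them. Write $X=\rho\,\omega$ and $y=\tanh p$, where $\rho=\sech p$ and $|\omega|=1$. Then
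\begin{align*}
\cA=\int\rho^5\,V(\omega)\,\sqrt{(p')^2+|\omega'|^2}\,.
\end{align*}
Half of a meridian has weighted length $\cA_0=\int_0^\infty\sech^5p\,dp$.

Fix a smooth function $\chi$ that vanishes on $(-\infty,1]$ and is one on $[2,\infty)$. For large $\sigma$ and $u\in[0,\sigma]$, define the \emph{zigzag} $B=(p,\alpha)$ by
\begin{align*}
\alpha=\tfrac25\,\chi(\sigma-u)\arctan\e^{-5u}\,,\qquad p=\int_u^\sigma\sqrt{1-(\alpha')^2}\,.
\end{align*}
It has unit speed in the $(p,\alpha)$ plane; let $\nu$ be its unit normal. Set $Q=\cosh5u$. For $u\le\sigma-2$, we have $\alpha'=-1/Q$ and $p'=-\tanh5u$. Since $\alpha(0)=\pi/10$, the arc $\omega=\e^{\mathrm i\alpha}x(s)$ extends by \eqref{e:refl} to a smooth simple closed curve. From now on, $\rho$ is evaluated on $B$, and
\begin{align*}
\lambda=\rho(0)\,,\qquad m=(\rho/\lambda)^{5/2}\,.
\end{align*}
Up to bounded factors, $\lambda$ is $\e^{-\sigma}$, $\rho$ is $\lambda\e^u$, and $m^2$ is $Q$.

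\vskip1mm\noindent
{\bf Conventions.} Powers of $\sigma$ will be harmless. We write $a\lesssim b$ if $a\le C\sigma^Cb$ for some $C$, and $a\approx b$ if $a\lesssim b\lesssim a$. Functions of $u$ are viewed as functions of $u/\sigma\in[0,1]$, so the function spaces do not depend on $\sigma$. The pairing $\langle\cdot,\cdot\rangle$ is that of $L^2(du)$. A quantity is $O(\lambda^c)$ if it \emph{and each of its derivatives} is $\lesssim\lambda^c$; the constants may depend on the number of derivatives. If it depends on a function $w$, this includes Fr\'echet derivatives in $w$, as maps from $C^{k+2}$ to $C^k$, on sets where $w=O(1)$. These bounds are preserved by composition. They are preserved by the implicit function theorem when the linearization has an $O(1)$ inverse and the initial error is $O(\lambda^c)$ with $c>0$. A quantity is \emph{negligible} if it is $O(\lambda^c)$ for every $c$.

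\subsection{The weighted length of a graph}

Given $W=(W_0,W_1,\dots,W_4)$ with values in $\RR\times\CC^4$, set $\varphi=W/m$. Let $\Phi(\sigma,s,W)$ be the curve with
\begin{align*}
(\tilde p,\tilde\alpha)=B+\varphi_0\,\nu\,,\qquad\omega=\e^{\mathrm i\tilde\alpha}\,\frac{x+\sum_{j\ge1}\varphi_je_j}{|x+\sum_{j\ge1}\varphi_je_j|}\,.
\end{align*}
We always impose the parity that comes from \eqref{e:refl}. Namely, $W_0$ is even at $u=0$ and odd at $u=\sigma$, while, for $j\ge1$, $\re W_j$ is even and $\im W_j$ is odd at both ends. We call $W_j$ the $j$-th \emph{sector}. Define
\begin{align*}
f(\sigma,s,w)=\lambda^{-7}\big(\cA(\Phi(\sigma,s,\lambda w))-\cA_0\big)\,.
\end{align*}
This is invariant under each of $w_1\mapsto-w_1$ and $w_2\mapsto-w_2$.

\begin{Pro}\label{p:exp}
There is a constant $c_0>0$ so that
\begin{align}\label{e:f}
f=-c_0+\tfrac12\langle Lw,w\rangle+\lambda f_1+O(\lambda^2)\,,
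\end{align}
where $f_1=O(1)$ is the sum of a linear and a cubic form in $w$. The operator $L=L_0\oplus\dots\oplus L_4$ is given by
\begin{align*}
\langle L_0W,W\rangle&=\int(W')^2+\Big(\frac{m''}m-\frac{25}{Q^2}+O(\lambda^2)\Big)W^2\,,\\
\langle L_jW,W\rangle&=\int|W'|^2+\frac{m''}m|W|^2+2\alpha'\im(\bar WW')-\kappa_j(\re W)^2\,.
\end{align*}
Moreover,
\begin{align}\label{e:m}
\frac{m''}m=\frac{25}4+\frac{25}{4Q^2}-\frac{35}4\sech^2(\sigma-u)+O(\lambda^2)\,.
\end{align}
\end{Pro}

\begin{proof}
We begin with $W=0$. Let $r=\e^{-p(0)}=\lambda/2+O(\lambda^3)$. Then $\e^{-p}=rQ^{1/5}(1+O(\lambda^{10}))$ and $1-|p'|=\e^{-5u}/Q+O(\lambda^{10})$. We have
\begin{align*}
\cA-\cA_0=\int_0^\sigma\rho^5(1-|p'|)\,du-\int_{p(0)}^\infty\sech^5p\,dp\,.
\end{align*}
Insert $\sech^5p=32\big(\e^{-5p}-5\e^{-7p}+O(\e^{-9p})\big)$. The terms of order $r^5$ cancel, leaving
\begin{align*}
\cA-\cA_0=-160\,r^7\left(\int_0^\infty Q^{2/5}\e^{-5u}\,du-\frac17\right)+O(\lambda^9)\,.
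\end{align*}
The integral is greater than $\frac15$, so this is $-c_0\lambda^7+O(\lambda^9)$ with $c_0>0$.

Where $\chi=1$, the curve $B$ is a geodesic for the density $\e^{-5p}$, since $\e^{-5p}\alpha'$ is constant. The $p$ component of $\nu$ is $\pm\alpha'$. Hence, its weighted curvature for the density $\sech^5p$ is $O(\rho^2/Q)$, and this bound also holds where $\chi\ne1$. Since $\rho^5=\lambda^5m^2$ and $\rho^2/m=O(\lambda^2)$, the linear term of $\cA$ is $\lambda^5\int O(\lambda^2)\,W_0$.

The integrand of $\cA$ is $\lambda^5m^2$ times an $O(1)$ function of $\varphi$ and $\varphi'$. Thus, for $k\ge2$, the terms of degree $k$ in $w$ are $O(\lambda^{5+k})$. This gives the form of \eqref{e:f}.

It remains to compute the quadratic terms. The curvature of $B$ is $\pm5/Q+O(\lambda^5)$, so the second variation in $\varphi_0$ is
\begin{align*}
\int\rho^5\big[(\varphi_0')^2-(25/Q^2+O(\lambda^2))\,\varphi_0^2\big]\,.
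\end{align*}
For $j\ge1$, we have to second order that $|\omega'|^2=(\alpha')^2+2\alpha'\im(\bar\varphi_j\varphi_j')+|\varphi_j'|^2$. By \eqref{e:V}, the second variation is
\begin{align*}
\int\rho^5\big[|\varphi_j'|^2+2\alpha'\im(\bar\varphi_j\varphi_j')-\kappa_j(\re\varphi_j)^2\big]\,.
\end{align*}
There are no cross terms. Now substitute $\varphi=W/m$. Finally,
\begin{align*}
m''/m=\big(\tfrac{25}4-\tfrac{35}4\rho^2\big)(p')^2-\tfrac52\,p''\tanh p\,,
\end{align*}
which gives \eqref{e:m} since $\rho^2/Q^2=O(\lambda^2)$.
\end{proof}

\subsection{The kernel of $L$}

Changing $\sigma$ or $s$ gives an approximate kernel in sectors $0$ and $4$. To remove it, let $\cW$ be the space of $w$ with $\int w_0=\int\re w_4=0$. Unless we say otherwise, $L$ will mean its compression to $\cW$.

\begin{Pro}\label{p:spec}
There is a self-adjoint operator $\cT_\sigma$ on real functions so that:
\begin{enumerate}
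\item $L$ has an $O(1)$ inverse in sectors $0$, $3$ and $4$.
\item For $i=1,2$, the real part maps $\ker L_i$ isomorphically to $\ker(\cT_\sigma-\kappa_i)$. On the complement of the kernel, $L_i^{-1}\lesssim1+d^{-1}$, where $d$ is the distance from $\kappa_i$ to the rest of the spectrum of $\cT_\sigma$.
\item The eigenvalues of $\cT_\sigma$ in $[6.5,7]$ are simple. They are $\mu_j(\sigma)=\frac{25}4+\zeta^2$, where
\begin{align}\label{e:quant}
\zeta\,\sigma+\vartheta(\zeta)=j\pi+O(\lambda^{1/4})\,,\qquad j\in\ZZ\,,
\end{align}
for a fixed smooth function $\vartheta$. Each eigenfunction $W$ has $\|\rho W\|_{L^2}\gtrsim\|W\|_{L^2}$.
\end{enumerate}
\end{Pro}

The next lemma describes the oscillating solutions on the neck.

\begin{Lem}\label{l:neck}
Let $h=Q^{-3/2}$ and $0<\zeta\le1$. The solutions on $[0,\infty)$ of
\begin{align}\label{e:neck}
-W''+\Big(\frac9{4Q^2}-\zeta^2\Big)W=-\frac{40}\pi\langle W,h\rangle\,h\,,\qquad W'(0)=0\,,
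\end{align}
form a line that depends smoothly on $\zeta$. It is spanned by a function equal to $\cos(\zeta u+\vartheta_1(\zeta))$ up to an error, with derivatives, of size $\e^{-5u}$.
\end{Lem}

\begin{proof}
Let $y$ solve the equation with zero right side and $y(0)=1$, $y'(0)=0$. Since $|y''|\le\frac94|y|$, we have $y\ge2-\cosh\frac{3u}2\ge2-Q^{1/2}$. Therefore,
\begin{align}\label{e:pos}
\langle y,h\rangle\ge2\int_0^\infty Q^{-2}-\int_0^\infty Q^{-1}=\frac25-\frac\pi{10}>0\,.
\end{align}
Let $y_1$ solve the equation with right side $-\frac{40}\pi h$ and zero initial data. The solutions of \eqref{e:neck} are the functions $by+b_1y_1$ with $b\langle y,h\rangle=b_1(1-\langle y_1,h\rangle)$. By \eqref{e:pos}, this is a line.

Each solution is asymptotic to a combination of $\cos\zeta u$ and $\sin\zeta u$. If this combination is zero, then Green's identity with $y$ gives $\langle W,h\rangle\langle y,h\rangle=0$. Thus $\langle W,h\rangle=0$, and $W$ is a decaying multiple of $y$. Since the potential is integrable, $W=0$.
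\end{proof}

\begin{proof}[Proof of Proposition \ref{p:spec}]
On imaginary $W$, the form of $L_j$ is $\int m^2|\varphi'|^2$ with Dirichlet conditions. It is uniformly positive by Hardy's inequality, since $m^2$ is comparable to $\e^{5u}$. Minimizing over $\im W$ gives the form of an operator $\cT_\sigma-\kappa_j$ on $\re W$. This defines $\cT_\sigma$ and gives (2).

To compute $\cT_\sigma$, replace $\alpha'$ by $-m^{-2}$, which changes it by $O(\lambda^2)$. If $\varphi=\varphi^r+\mathrm i\varphi^i$, then the cross term becomes $-4\int\varphi^r(\varphi^i)'$. The minimizer has $m^2(\varphi^i)'=2(\varphi^r-b)$, where $b$ is the mean of $\varphi^r$ for the measure $m^{-2}du$. The minimum value is $-4\int m^{-2}(\varphi^r-b)^2$. Using \eqref{e:m} and $\int_0^\infty Q^{-1}=\pi/10$, we get
\begin{align*}
\cT_\sigma=-\partial_u^2+\frac{25}4+\frac9{4Q^2}-\frac{35}4\sech^2(\sigma-u)+\frac{40}\pi\langle\cdot,h\rangle\,h+O(\lambda^2)\,,
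\end{align*}
with Neumann conditions. The error is a bounded operator on $L^2$.

As $\sigma\to\infty$, a partition of unity shows that the spectrum below $\frac{25}4$ converges to that of the two half-line operators at the ends. The one at $u=0$ is at least $\frac{25}4$. The one at $u=\sigma$ is
\begin{align}\label{e:outer}
-\partial^2+\tfrac{25}4-\tfrac{35}4\sech^2\,.
\end{align}
This has the Neumann eigenfunctions $\sech^{5/2}$ and $(1-3\sinh^2)\sech^{5/2}$, with eigenvalues $0$ and $6$. They have no zero and one zero, so they are the first two. Hence, $\cT_\sigma$ has just one eigenvalue below $5.9$. Cutting off $\sech^{5/2}(\sigma-u)$ shows that this eigenvalue is $\lesssim\lambda^{1/2}$ in absolute value, and that its normalized eigenfunction has integral bounded away from zero. Therefore, $\cT_\sigma-\kappa_3$ is uniformly invertible, and $\cT_\sigma\ge c/\sigma$ on functions with mean zero.

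Sector $0$ is similar. The operator at $u=0$ is $-\partial^2+\frac{25}4-\frac{75}4Q^{-2}$, which has the positive ground state $Q^{-1/2}$ with eigenvalue zero. The operator at $u=\sigma$ is \eqref{e:outer} with a Dirichlet condition, which is positive. This gives (1) in $L^2$, and the $C^k$ bounds follow from the equation.

For (3), let $W^{\rm in}$ be the function from Lemma \ref{l:neck}. Let $W^{\rm out}$ be the Neumann solution for \eqref{e:outer} with eigenvalue $\frac{25}4+\zeta^2$, normalized to be asymptotic to $\cos(\zeta(\sigma-u)+\vartheta_2(\zeta))$. Set $\vartheta=\vartheta_1+\vartheta_2$. If $\zeta\sigma+\vartheta\in\pi\ZZ$, then $W^{\rm in}$ and $\pm W^{\rm out}$ patch together in the middle third of $[0,\sigma]$ with error $\lesssim\lambda^{1/2}$. This gives an eigenvalue within $\lesssim\lambda^{1/2}$ of $\frac{25}4+\zeta^2$.

Conversely, a normalized eigenfunction solves the inner equation on $[0,\frac{2\sigma}3]$ and the outer one on $[\frac\sigma3,\sigma]$, each with error $\lesssim\lambda^{1/2}$. The homogeneous solutions are bounded. By variation of constants and \eqref{e:pos}, the eigenfunction is within $\lesssim\lambda^{1/2}$ of a multiple of $W^{\rm in}$ on the first interval, and of a multiple of $W^{\rm out}$ on the second. Comparing these on the overlap gives \eqref{e:quant} with an error $\lesssim\lambda^{1/2}$. It also gives simplicity and the bound for $\|\rho W\|$. The gaps between eigenvalues are comparable to $1/\sigma$, so each $\mu_j$ is $O(1)$. Interpolation now bounds the derivatives of the error in \eqref{e:quant}.
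\end{proof}

\subsection{Walls}

By \eqref{e:quant}, $-\mu_j'$ is comparable to $1/\sigma$. A \emph{wall of type $i$}, for $i=1,2$, is a curve $\mu_j(\sigma)=\kappa_i(s)$. It is a graph over $0\le s\le\frac1{10}$, on which $\sigma$ differs from $j\pi(\kappa_i(s)-\frac{25}4)^{-1/2}$ by a bounded amount. A \emph{corner} is a point where two walls of different types meet. We write $i'=3-i$, and we only use the region
\begin{align}\label{e:region}
\tfrac12\,\sigma^{-1/10}\le s\le\tfrac1{10}\,.
\end{align}
There, $\kappa_1'\approx1$ and $-\kappa_2'\approx1$.

Along a wall of type $i$, the derivative in $s$ of $\mu_j(\sigma)-\kappa_{i'}(s)$ is a sum of two terms with the same sign, each comparable to $s$. Consequently:
\begin{itemize}
\item[(W1)] The distance between consecutive corners is comparable to $1/(\sigma s)$.
\item[(W2)] The distance from $\kappa_{i'}$ to the spectrum of $\cT_\sigma$ is $\gtrsim$ the distance from $s$ to the nearest corner.
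\end{itemize}

Let $L_\sigma$ and $L_s$ be the derivatives of the quadratic form $L$. On a wall of type $i$, let $\psi_i$ span $\ker L_i$ and set $n_i=\int(\re\psi_i)^2$. Differentiating along the wall gives
\begin{align}\label{e:Ls}
\langle L_s\psi_i,\psi_i\rangle=-\kappa_i'\,n_i\,,\qquad\langle L_\sigma\psi_i,\psi_i\rangle=\mu_j'\,n_i<0\,.
\end{align}
We can therefore normalize $\psi_i$ by
\begin{align}\label{e:norm}
\langle L_\sigma\psi_i,\psi_i\rangle=-14\,c_0\,.
\end{align}
This is where the sign of $c_0$ is used. We have $\psi_i=O(1)$ and $n_i\approx1$. At a corner, we set $\psi(\phi)=\cos\phi\,\psi_1+\sin\phi\,\psi_2$, which satisfies \eqref{e:norm} for every $\phi$.

\section{Slow motion}\label{s:slow}

Throughout this section, $K$ is a fixed large integer and $\sigma$ is large depending on $K$. We will construct, in Proposition \ref{p:path}, a path that solves \eqref{e:flow} up to $O(\lambda^K)$ and along which $s$ does not converge. Two scales will be used:
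\begin{align*}
\ell=\lambda^{1/100}\,,\qquad\delta=\lambda^{3/2}\,.
\end{align*}

\subsection{The flow in coordinates}

Let $Y=(\sigma,s,w)$ stand for the curve $\Phi(\sigma,s,\lambda w)$. Every normal field along it is $(\lambda\,\partial_W\Phi\,v)^\perp$ for a unique function $v$, not necessarily in $\cW$. We call $v$ the \emph{coordinate} of the field. The $L^2$ norm squared of the field, with weight $V|\gamma'|$, is $\lambda^7\langle\sM v,v\rangle$ for a symmetric matrix function
\begin{align*}
\sM=\rho^2\,(\mathrm{Id}+O(\lambda))\,.
\end{align*}
Let $\sG$ be the gradient of $f$ with respect to all variations of $w$, for the pairing $\langle\cdot,\cdot\rangle$. The coordinate of $-\vec H$ is $\sM^{-1}\sG$.

We write variations of $Y$ as
\begin{align*}
I\xi=(\xi_\sigma,\lambda^{7/2}\xi_s,\xi_w)\,,\qquad\xi_w\in\cW\,.
\end{align*}
The factor $\lambda^{7/2}$ makes the three directions comparable in $L^2$. The normal part of this variation has coordinate $\Lambda\xi=\xi_w+\xi_\sigma Z_\sigma+\xi_sZ_s$, where
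\begin{align}\label{e:Z}
Z_\sigma=\pm\lambda^{-1}m\,\alpha'\,\mathbf 1_0+O(1)\,,\qquad Z_s=\rho^{5/2}|x'|\,\mathbf 1_4+O(\lambda^{7/2})\,.
\end{align}
Here $\mathbf 1_j$ is the constant one in sector $j$. Indeed, $\langle\partial_\sigma B,\nu\rangle=\pm\alpha'+O(\lambda^5)$, and the other contributions to $\partial_\sigma\Phi$ and $\partial_s\Phi$ contain a factor $\varphi$ or $\varphi'$, which is $O(\lambda/m)$. It follows from \eqref{e:Z} that $\rho\,\Lambda=O(1)$. It also follows that $\Lambda$ is bijective with an $O(1)$ inverse.

If $\dot Y=I\xi$, then \eqref{e:flow} says that $\sM\Lambda\xi=\sG$. Applying the adjoint $\Lambda^*$, this becomes
\begin{align}\label{e:grad}
\cM\,\xi=\cG\,,
\end{align}
where $\cM=\Lambda^*\sM\Lambda=O(1)$ and
\begin{align*}
\cG=\Lambda^*\sG=(\cG_\sigma,\cG_s,\cG_w)=\big(\lambda^{-7}\partial_\sigma(\lambda^7f),\ \lambda^{7/2}\partial_sf,\ \partial_wf|_\cW\big)\,.
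\end{align*}
By Proposition \ref{p:exp},
\begin{align}\label{e:G}
\cG_\sigma=7c_0-\tfrac72\langle Lw,w\rangle+\tfrac12\langle L_\sigma w,w\rangle+O(\lambda)\,,\qquad\cG_w=Lw+O(\lambda)\,.
\end{align}
If $w=\psi$ is in the kernel of $L$ and satisfies \eqref{e:norm}, then both of these are $O(\lambda)$. At such a point, their derivative in $(\sigma,w)$ is, up to $O(\lambda)$, the symmetric operator
\begin{align*}
\cH(\xi_\sigma,\xi_w)=\big(b\,\xi_\sigma+\langle L_\sigma\psi,\xi_w\rangle,\ \xi_\sigma L_\sigma\psi+L\xi_w\big)\,,\qquad b=O(1)\,.
\end{align*}

\begin{Lem}\label{l:H}
On a wall of type $i$, with $\psi=\psi_i$, the operator $\cH$ is the direct sum of $L_{i'}$ and an operator with an $O(1)$ inverse. At a corner, with $\psi=\psi(\phi)$, its kernel is spanned by $(0,\partial_\phi\psi)$ and it has an $O(1)$ inverse on the complement.
\end{Lem}

\begin{proof}
Pairing the second component with $\psi$ determines $\xi_\sigma$, by \eqref{e:norm}. Proposition \ref{p:spec} then determines $\xi_w$ modulo $\ker L$, and the first component determines the coefficient of $\psi$. At a corner, $\langle L_\sigma\psi,\partial_\phi\psi\rangle=0$ since \eqref{e:norm} holds for all $\phi$.
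\end{proof}

\subsection{Slow curves and surfaces}

Consider a family $Y(q)$, where $q=s$ or $q=(s,\phi)$, together with a vector field $\Xi$ in $q$. Write $\Xi=I\beta$, where $I$ again multiplies the $s$ component by $\lambda^{7/2}$, and let $T=I^{-1}DY\,I$. We call the family \emph{slow} if
\begin{align*}
\cR=\cM\,T\beta-\cG=O(\lambda^K)\,.
\end{align*}
Integral curves of $\Xi$ then solve \eqref{e:flow} up to $O(\lambda^K)$. Let $S$ be the $s$ component of $\Xi$.

\begin{Lem}\label{l:curve}
Each wall of type $i$ has a slow curve $Y(s)$ with $w_{i'}=0$. It is within $O(\lambda)$ of the wall, $w=\psi_i+O(\lambda)$, and
\begin{align*}
S=-\lambda^7\big(b\,\kappa_i'+O(\lambda)\big)\,,\qquad b\approx1\,.
\end{align*}
In particular, $\dot s<0$ if $i=1$, $\dot s>0$ if $i=2$, and $\dot\sigma\approx\lambda^7$ in both cases.
\end{Lem}

\begin{proof}
We work in the invariant subspace $w_{i'}=0$. By Lemma \ref{l:H} and the implicit function theorem, we can solve $\cG_\sigma=\cG_w=0$ for $(\sigma,w)$ as functions of $s$. Call this curve $Y_0$. By \eqref{e:Ls},
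\begin{align*}
\cG_s=\lambda^{7/2}\big(-\tfrac12\kappa_i'n_i+O(\lambda)\big)
\end{align*}
along $Y_0$. Thus $(Y_0,\beta=0)$ has $\cR=O(\eta)$ with $\eta=\lambda^{7/2}$.

For a correction $\mathbf d=(d\sigma,dw,d\beta)$, let
\begin{align}\label{e:cL}
\cL\,\mathbf d=\cM\,T\,d\beta-\cH(d\sigma,dw)\,.
\end{align}
Here $\cM$, $T$ and the exact derivative $\cH$ are evaluated at $Y_0$, and the last term has no $s$ component. Since $\cM_{ss}=\langle\sM Z_s,Z_s\rangle\approx1$, the operator $\cL$ has an $O(1)$ inverse.

Suppose that $(Y,\beta)$ is within $O(\eta)$ of $(Y_0,0)$. A correction $\mathbf d=O(\eta^k)$ changes $\cR$ by $\cL\mathbf d+O(\eta^{k+1})$. This is because the terms that differentiate $\mathbf d$ in $q$ are multiplied by $\beta$ or by $\lambda^{7/2}$. Taking $\mathbf d=-\cL^{-1}\cR$ therefore gains a factor $\eta$, and finitely many steps give $\cR=O(\lambda^K)$. The first step gives $\beta=\cG_s/\cM_{ss}+O(\lambda^7)$, which is the formula for $S$.
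\end{proof}

The next lemma joins the two slow curves through a corner. In it, $O(\cdot)$ refers to derivatives in $s/\ell$ and $\phi$.

\begin{Lem}\label{l:surf}
Each corner $(\sigma_*,s_*)$ has a slow surface $Y(s,\phi)$, defined for $|s-s_*|\le4\ell$ and $0\le\phi\le\frac\pi2$, so that:
\begin{enumerate}
\item $Y=(\sigma_*,s,\psi(\phi))+O(\ell)$ and $\beta=O(\ell)$.
\item The edges $\phi=0$ and $\phi=\frac\pi2$ are the slow curves of types $1$ and $2$. Near them, $S$ differs from its value on the edge by $O(\lambda^{7/2})\sin^2\phi\cos^2\phi$.
\item The $\phi$ component of $\Xi$ is $N(s,\phi)\sin\phi\cos\phi$, where $\partial_sN\approx1$.
\item On $\{s=s_*\}$, the functions $\beta$, $N$ and $\sigma-\sigma_*$ are $O(\lambda^2)$.
\end{enumerate}
\end{Lem}

\begin{proof}
We let $\phi$ range over the whole circle. Every step will commute with the symmetries $w_2\mapsto-w_2$ and $w_1\mapsto-w_1$, which act by $\phi\mapsto-\phi$ and $\phi\mapsto\pi-\phi$.

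We first construct a circle of approximate critical points at $(\sigma_*,s_*)$. By the symmetries, $f_1$ has no term that involves only $w_1$ and $w_2$. Thus $\partial_wf_1(\psi(\phi))$ lies in sectors $0$, $3$ and $4$, and we can solve $L\hat w=-\partial_wf_1(\psi(\phi))$ with $\hat w=O(1)$. For any $r=1+O(\lambda)$, the function $w_*=r\psi(\phi)+\lambda\hat w$ has $\cG_w=O(\lambda^2)$. By \eqref{e:norm} and \eqref{e:G}, we can choose $r=r(\phi)$ so that $\cG_\sigma=0$.

Set $Y_0=(\sigma_*,s,w_*(\phi))$. Then $(Y_0,0)$ has $\cR=O(\ell)$, and $\cR=O(\lambda^2)$ on $\{s=s_*\}$. Define $\cL$ by \eqref{e:cL}, with all coefficients evaluated at $(\sigma_*,s_*,\psi(\phi))$ and with $dw\perp\partial_\phi\psi$. The columns of $T$ are $T_s=(0,1,0)$ and $T_\phi=(0,0,\partial_\phi\psi)$, and the range of $\cH$ is their annihilator. The fields $\Lambda T_s$ and $\Lambda T_\phi$ lie in different sectors up to $O(\lambda)$. By \eqref{e:Z} and (3) in Proposition \ref{p:spec}, their Gram matrix for $\sM$ has an $O(1)$ inverse. Hence, so does $\cL$.

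The iteration in the previous proof now applies with $\eta=\ell$ and gives (1). Since $\cL^{-1}$ acts pointwise in $q$, induction shows that $\cR$ and all corrections stay $O(\lambda^2)$ on $\{s=s_*\}$. The symmetries imply that $S$ is even and the $\phi$ component of $\Xi$ is odd about each edge. This gives (4), the form of $\Xi$ in (3), and the bound in (2).

To compute $N$, pair the equation for the first correction with $T_\phi$. By \eqref{e:Ls},
\begin{align*}
\langle\cM T_\phi,T_\phi\rangle\,\beta_\phi&=(s-s_*)\langle L_s\psi,\partial_\phi\psi\rangle+O(\ell^2)\\
&=(s-s_*)\,(\kappa_1'n_1-\kappa_2'n_2)\sin\phi\cos\phi+O(\ell^2)\,.
\end{align*}
Since $\kappa_1'n_1-\kappa_2'n_2\approx1$, we get $\partial_sN\approx1$.

Finally, by symmetry, the edge $\phi=0$ lies in $\{w_2=0\}$ and is slow. Its difference $\mathbf d$ from the curve in Lemma \ref{l:curve} is $O(\ell)$. If $\mathbf d=O(\ell^k)$, then $\cL\mathbf d=O(\ell^{k+1})+O(\lambda^K)$. Hence, $\mathbf d=O(\lambda^K)$. The other edge is the same. After changing the surface by $O(\lambda^K)$, the edges agree exactly with the slow curves.
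\end{proof}

\subsection{An approximate solution}

We say that a point of the path is \emph{near a corner} if it lies on the slow surface of that corner.

\begin{Pro}\label{p:path}
Given $0\le s_-<s_+\le\frac1{12}$, there is a smooth path $Y(\tau)$, $\tau\ge0$, with $\sigma(0)$ as large as we like, that lies in the slow curves and surfaces and satisfies $\dot q=\Xi$ up to negligible errors. Moreover:
\begin{enumerate}
\item $\sigma\to\infty$, and the limit points of $s(\tau)$ are exactly $[s_-,s_+]$.
\item $|\dot\sigma|+|\dot s|+\lambda\,|\dot w|_{C^k}\lesssim\lambda^{5/2}$ for each $k$, $|\beta|\lesssim\delta$, and $|\Xi|\gtrsim\lambda^7$.
\item $\sigma$ never decreases by more than one, and the time spent in any unit interval of $\sigma$ is $\lesssim\lambda^{-7}$.
\item The path lies on a slow curve except where $|s-s_*|\le3\delta$ for a corner.
\end{enumerate}
\end{Pro}

\begin{proof}
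We first describe how to change walls. Suppose that the path approaches a corner on a wall of type $1$, so $s>s_*$ and $\dot s<0$. Consider the orbit of $\Xi$ through $(s_*+\delta,\frac\pi4)$. By (3) and (4) in Lemma \ref{l:surf}, and since $\lambda^2\ll\delta$,
\begin{align}\label{e:N}
N\approx s-s_*\quad\text{for }s-s_*\ge\delta/2\,.
\end{align}
Note that $\frac d{d\tau}\log\tan\phi=N$. Thus the orbit stays in the \emph{middle region} $\{\sin\phi\cos\phi\ge\lambda^2\}$ for a time $\lesssim\delta^{-1}$. During this time, $s$ changes by $\lesssim\lambda^{7/2}\delta^{-1}=\lambda^2\ll\delta$.

Outside the middle region, $S$ is within $\lesssim\lambda^{15/2}$ of its value on the nearer edge. Therefore, $|S|\approx\lambda^7$ and $s$ moves away from $s_*$ in both directions of time. Going backward, the orbit approaches the edge of type $1$; going forward, it approaches the edge of type $2$. It takes a time $\gtrsim\delta\lambda^{-7}$ to reach $s-s_*=2\delta$. By \eqref{e:N}, its distance to the edge is then negligible, since $\delta^2\lambda^{-7}=\lambda^{-4}$. We cut off this distance in $2\delta\le s-s_*\le3\delta$, keep the equation $\dot s=S$, and continue on the edges.

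This is a \emph{turn} from type $1$ to type $2$. The orbit through $(s_*-\delta,\frac\pi4)$ gives a turn from type $2$ to type $1$ in the same way. Alternatively, the path can \emph{pass} a corner by staying on its slow curve.

Start on a wall of type $2$, with $s$ close to $\frac12(s_-+s_+)$ and not near a corner. On a wall of type $2$, turn at the first corner with $s_*\ge s_+$. On a wall of type $1$, turn at the first corner with $s_*\le s_-+\sigma_*^{-1/10}$. Pass all other corners. By (W1), the path stays in \eqref{e:region}, and the turning points tend to $s_\pm$ as $\sigma\to\infty$. Between consecutive turns, $\sigma$ is multiplied by a factor greater than some fixed number larger than one. This gives (1). Claim (4) holds by construction, and (3) follows from Lemma \ref{l:curve}.

On slow curves, (2) follows from Lemma \ref{l:curve}. Where $|s-s_*|\le3\delta$, (1) and (4) in Lemma \ref{l:surf} give $|\beta|+|\partial_\phi\sigma|\lesssim\delta$. Hence $|\dot w|\lesssim\delta$, $|\dot s|\lesssim\lambda^{7/2}$ and $|\dot\sigma|\lesssim\delta^2$. The lower bound for $|\Xi|$ comes from $\dot\phi$ in the middle region and from $\dot s$ elsewhere.
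\end{proof}

\section{The linearized flow}\label{s:lin}

Throughout this section, $Y(\tau)$ is the path from Proposition \ref{p:path} and $\dot Y=I\xi$. We look for a solution of \eqref{e:flow} of the form $\Phi(\sigma,s,\lambda(w+v))$, where $v$ need not lie in $\cW$. The equation is $\cF(v)=0$, where
\begin{align*}
\cF(v)=\sM\,(\dot w+\dot v+\xi_\sigma Z_\sigma+\xi_sZ_s)-\sG\,,
\end{align*}
and $\sM$, $Z_\sigma$, $Z_s$, $\sG$ are evaluated at $w+v$. This is a quasilinear system that is parabolic in $-\tau$. We have $\cF(0)=O(\lambda^K)$. Let $P$ be the linearization of $\cF$ at $0$.

Fix a H\"older exponent. Let $\|h\|_k$ be the supremum over $\tau\ge0$ of $\lambda(\tau)^{-k}$ times the parabolic H\"older norm of $h$ on the time interval $[\tau,\tau+1]$. Define $\|v\|_{2,k}$ in the same way, including two space derivatives and one time derivative. The main result of this section is:

\begin{Pro}\label{p:lin}
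There is a constant $C_0$, independent of $K$ and $k$, so that if $K,k\ge C_0$ and $\sigma(0)$ is large, then $P$ has a linear right inverse $\cS$ with
\begin{align*}
\|\cS h\|_{2,k-C_0}\le\|h\|_k\,.
\end{align*}
\end{Pro}

We will first solve modulo the tangent spaces of the slow curves and surfaces, and then solve an ODE along them. We have
\begin{align*}
Pv=\sM\dot v-\sA v+\mathsf Bv\,,
\end{align*}
where $\sA=\partial_w\sG$ is a symmetric second order operator and $\mathsf B$ has order one. The coefficients of $\sA$ and $\rho^{-2}\sM$ are $O(1)$ functions of $\sigma$, $s$ and the derivatives of $\lambda w$. By \eqref{e:Z} and (2) in Proposition \ref{p:path},
\begin{align}\label{e:slowcoef}
\text{the coefficients of }\dot\sA\,,\ \rho^{-2}\dot\sM\ \text{ and }\ \rho^{-2}\mathsf B\ \text{ are }\lesssim\lambda^{5/2}\,.
\end{align}

At a fixed time, let $|v|^2=\langle\sM v,v\rangle$ and $|h|_*^2=\langle\sM^{-1}h,h\rangle$. These norms are comparable to $\|\rho v\|_{L^2}$ and $\|\rho^{-1}h\|_{L^2}$. The operator $A=\sM^{-1}\sA$ is self-adjoint for $|\cdot|$. Since $\rho\ge\lambda$ and the derivatives of $\log\rho$ are $O(1)$, the elliptic estimate gives
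\begin{align}\label{e:ell}
\|\rho^{-1}v\|_{H^2}\lesssim|Av|+\lambda^{-2}|v|\,.
\end{align}

\subsection{A spectral gap}

Let $E=\Lambda T$. Its columns $E_s$ and $E_\phi$ are the coordinates of the tangent vectors to the slow curve or surface. We have $\rho E=O(1)$ and $|\dot E|\lesssim\delta$, and the Gram matrix of $E$ has inverse $\lesssim1$. In the next lemma, there are two cases:
\begin{itemize}
\item[(a)] $|s-s_*|\le\ell$ for some corner. Then $E=(E_s,E_\phi)$, and we set $g=1$.
\item[(b)] Otherwise, $E=E_s$, and we set $g=\ell$.
\end{itemize}

\begin{Lem}\label{l:gap}
We have $|AE|\lesssim g\,\ell$. If $v$ is orthogonal to $E$, then $|v|\lesssim g^{-1}|Av|$.
\end{Lem}

\begin{proof}
For a variation $\eta=(\eta_\sigma,\eta_s,\eta_w)$, let $\|\eta\|=|\eta_\sigma|+|\eta_s|+\|\eta_w\|_{H^2}$. We claim that
\begin{align}\label{e:compare}
|D\sG(I\eta)-\sA\Lambda\eta|_*\lesssim\delta\,\|\eta\|\,.
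\end{align}
The variation $I\eta$ of $Y$ and the variation $\Lambda\eta$ of $w$ alone have the same normal part. They differ by a tangential field $b\,\partial_u$ with $|b|\lesssim\|\eta\|$, so the two variations of $\vec H$ differ by $b\,\vec H'$. The function $\sG$ is $\vec H$ times a matrix built from $\lambda$, $\Phi$ and its first derivatives. The relative change of this matrix is $\lesssim\|\eta\|$ for both variations. Hence, the difference in \eqref{e:compare} is pointwise $\lesssim\|\eta\|(|\sG|+|\sG'|)$. On a slow curve or surface,
\begin{align}\label{e:Gslow}
\sG=\sM E\beta+O(\lambda^K)\,.
\end{align}
Along the path, $|\sG|+|\sG'|$ is therefore $\lesssim\rho\,\delta$. This gives \eqref{e:compare}.

Now differentiate \eqref{e:Gslow} in the directions $\lambda^{7/2}\partial_s$ and $\partial_\phi$. We have $\beta=O(\ell)$ on a slow surface and $\beta=O(\lambda^{7/2})$ on a slow curve. By \eqref{e:compare}, $|AE|\lesssim\ell$ in case (a) and $|AE|\lesssim\delta$ in case (b). This gives the first claim.

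Since $\cG=\Lambda^*\sG$ and $\rho\Lambda=O(1)$, \eqref{e:compare} also gives
\begin{align}\label{e:DG}
\|D\cG(I\eta)\|_{L^2}\lesssim|A\Lambda\eta|+\delta\,\|\eta\|\,.
\end{align}
Write $v=\Lambda\eta+Eb$, where $\eta_s=0$ and, in case (a), $\eta_w\perp\partial_\phi\psi$. We have $\|\eta\|\lesssim g^{-1}\|D\cG(I\eta)\|_{L^2}$. In case (a), this follows from Lemma \ref{l:H}, since $Y$ is within $O(\ell)$ of $(\sigma_*,s_*,\psi(\phi))$. In case (b), it follows from Lemma \ref{l:H}, (W2), and (2) in Proposition \ref{p:spec}, since $Y$ is within $O(\lambda)$ of the wall.

Since $v\perp E$, both $|v|$ and $|b|$ are $\lesssim|\Lambda\eta|\lesssim\|\eta\|$. Thus \eqref{e:DG} and the first claim give
\begin{align*}
\|\eta\|\lesssim g^{-1}|Av|+(\ell+g^{-1}\delta)\,\|\eta\|\,.
\end{align*}
The last term can be absorbed.
\end{proof}

\subsection{Solving modulo the slow directions}

Cover $[0,\infty)$ by time intervals $J$, with bounded overlap, of length comparable to $\ell^{-2}$. On each $J$, $\lambda$ is almost constant and $s$ changes by much less than $\ell$. Choose a partition of unity $\chi_J$, and cutoffs $\tilde\chi_J$ supported in $J$ that are one on the support of $\chi_J$, with $|\dot{\tilde\chi}_J|\lesssim\ell^2$. Let $[h]_k$ be the supremum over $J$ of $\lambda^{-k}$ times the $L^2(J)$ norm of $|h|_*$.

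\begin{Lem}\label{l:mod}
There is a linear map $h\mapsto(v,b)$ with $Pv+\sM Eb=h$. On each $J$, the $L^2(J)$ norms of
\begin{align}\label{e:X}
|v|+|\dot v|+\lambda^2\|\rho^{-1}v\|_{H^2}+|b|
\end{align}
are $\lesssim\ell^{-1}\lambda^k\,[h]_k$. The component $b_\phi$ is supported where $|s-s_*|\le2\ell$ for a corner.
\end{Lem}

\begin{proof}
Freeze $\sM$, $A$ and $E$ at the center of $J$, using case (a) or (b) according to that point. Let $\Pi$ be the orthogonal projection to the span of $E$, and set $A^\perp=(1-\Pi)A(1-\Pi)$. By Lemma \ref{l:gap} and self-adjointness, $\|\Pi A\|\lesssim g\ell$. Therefore, on the complement of $E$, the self-adjoint operator $A^\perp$ has inverse $\lesssim g^{-1}$. Solve on the whole line
\begin{align*}
\dot v_J-A^\perp v_J=(1-\Pi)\,\sM^{-1}\chi_Jh\,,\qquad Eb_J=\Pi\,\sM^{-1}\chi_Jh\,.
\end{align*}
By the Fourier transform in $\tau$, the spectral theorem and \eqref{e:ell}, the $L^2$ norm of \eqref{e:X} for $(v_J,b_J)$ is $\lesssim g^{-1}$ times that of $|\chi_Jh|_*$.

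Set $(v,b)=\sum\tilde\chi_J(v_J,b_J)$. Relative to the norm of $\chi_Jh$, the errors in the equation from $J$ are as follows.
\begin{itemize}
\item The term $\Pi Av_J$ is $\lesssim\ell$.
\item The term $\dot{\tilde\chi}_Jv_J$ is $\lesssim\ell^2g^{-1}\le\ell$.
\item Freezing $\sA$ and $\sM$, and dropping $\mathsf B$, gives $\lesssim\lambda^{5/2}\ell^{-2}\lambda^{-2}g^{-1}\le\ell$, by \eqref{e:slowcoef}.
\item Freezing $E$ gives $\lesssim\delta\,\ell^{-2}g^{-1}\le\ell$.
\end{itemize}
Hence, $[Pv+\sM Eb-h]_k\le\frac12[h]_k$ if $\sigma(0)$ is large. The lemma follows by summing a Neumann series.
\end{proof}

\subsection{The slow directions}

The next lemma is where we use the direction in which the walls are crossed. The field $c$ in it is tangent to the slow curve, or to the slow surface when near a corner.

\begin{Lem}\label{l:ode}
There is a constant $C_1$, independent of $K$ and $k$, so that the following holds for $k\ge C_1$. If $b$ is as in Lemma \ref{l:mod}, then there is a field $c$, linear in $h$, with
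\begin{align}\label{e:ode}
\dot c-D\Xi\,c=Ib
\end{align}
up to negligible multiples of $[h]_k$. It satisfies $|c|\lesssim\lambda^{k-C_1}[h]_k$, and $c_\phi=0$ where $3.5\,\ell\le|s-s_*|\le4\ell$.
\end{Lem}

\begin{proof}
Near a corner, the transverse component $n=\Xi\wedge c$ must satisfy
\begin{gather}
\dot n=(\dv\Xi)\,n+\Xi\wedge Ib\,,\label{e:n}\\
\dv\Xi=N\cos2\phi+\partial_\phi N\,\sin\phi\cos\phi+\partial_sS\,.\label{e:div}
\end{gather}
For a turn, let $\tau_*$ be the time when $\phi=\frac\pi4$. For a pass, let it be the time when $N=0$, which is unique since $\partial_sN>0$. In both cases, and for both types of wall, the first term $N\cos2\phi$ is positive before $\tau_*$ and negative after $\tau_*$.

We claim that $\int_{\tau_1}^{\tau_2}\dv\Xi\le C\log\sigma$ when $\tau_*\le\tau_1\le\tau_2$, and that this integral is at least $-C\log\sigma$ when $\tau_1\le\tau_2\le\tau_*$.

For a pass, the second term in \eqref{e:div} vanishes. The integral of the third is the change in $\log|S|$, and $|S|\approx\lambda^7$. For a turn, $|N|\gtrsim\delta$. Outside the middle region, the last two terms are $\lesssim\lambda^2$, so the first term dominates. In the middle region, the integral of the third term is $\lesssim\lambda^{7/2}\delta^{-1}$. The integral of the second is
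\begin{align*}
\int\partial_\phi\log|N|\,d\phi=\int d\log|N|-\int\partial_s\log|N|\,ds\,.
\end{align*}
There $|N|\approx\delta$, and the total variation of $s$ is $\lesssim\lambda^2\ll\delta$. This proves the claim.

Solve \eqref{e:n} with $n(\tau_*)=0$. By the claim, the Green's function is $\lesssim1$. The time spent near the corner is $\lesssim\lambda^{-7}$, so $n$ is bounded by $\lambda^k[h]_k$ times a fixed negative power of $\lambda$.

Where $|s-s_*|\ge2\ell$, the source in \eqref{e:n} vanishes. In addition, $|\dv\Xi|\gtrsim\ell$ there, with the sign that makes $n$ decay away from $\tau_*$. Reaching $|s-s_*|=3\ell$ takes a time $\gtrsim\ell\lambda^{-7}$, so $n$ is negligible from then on. We cut it off before $3.5\,\ell$, and set $n=0$ away from the corners.

Now let $c=\Theta\,\Xi+n\,\Xi^\perp/|\Xi|^2$. The field $\Xi$ solves the homogeneous form of \eqref{e:ode} up to negligible errors. Therefore, what remains of \eqref{e:ode} prescribes $\dot\Theta$. Since $|\Xi|\gtrsim\lambda^7$, it is bounded by $|b|+|n|$ times a fixed negative power of $\lambda$. Set $\Theta(\tau)=-\int_\tau^\infty\dot\Theta$. By (3) in Proposition \ref{p:path}, this converges when $k$ is large and loses only another fixed power of $\lambda$.
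\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lin}]
For any path $q(\tau)$ in a slow curve or surface, \eqref{e:Gslow} shows that the error in \eqref{e:flow} is
\begin{align*}
\sM E\,I^{-1}(\dot q-\Xi(q))+O(\lambda^K)\,.
\end{align*}
Linearize this about our path in the direction $c$. The corresponding variation of curves differs from the variation $v=EI^{-1}c$ by a tangential field. As in \eqref{e:compare}, this changes the linearization only by terms that are linear in the error $\cF(0)$ and its first derivative. We get
\begin{align*}
P(EI^{-1}c)=\sM E\,I^{-1}(\dot c-D\Xi\,c)+O(\lambda^{K-5})\,c\,.
\end{align*}

Given $h$, take $(v,b)$ from Lemma \ref{l:mod} and $c$ from Lemma \ref{l:ode}. If $K$ is large compared to $C_1$, then
\begin{align*}
[P(v+EI^{-1}c)-h]_k\le\tfrac12[h]_k\,.
\end{align*}
A Neumann series gives an exact right inverse that loses a fixed power of $\lambda$ in these integral norms.

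It remains to pass to H\"older norms. By reflection, we can view the equation on a circle. The operator $\sM^{-1}P$ has scalar principal part. Its coefficients, their first derivatives and its ellipticity constant are bounded by fixed powers of $\lambda^{-1}$. After rescaling to boxes whose size is a fixed power of $\lambda$, the interior Schauder estimates therefore hold with a constant that is a fixed power of $\lambda^{-1}$. The estimate on $[\tau,\tau+1]$ only uses $[\tau,\tau+2]$, so it holds down to $\tau=0$. Increasing $C_0$ absorbs the powers of $\sigma$.
\end{proof}

\section{Nonuniqueness of blowdowns}

We can now correct the approximate solution and identify the blowdowns.

\begin{proof}[Proof of Theorem \ref{t:main}]
Part (1) is Lemma \ref{l:emb}. For (2), write $\cF(v)=\cF(0)+Pv+\mathcal N(v)$. The coefficients of $\cF$ are smooth functions of $v$ and $v'$, with derivatives bounded by fixed powers of $\lambda^{-1}$. After increasing $C_0$, we therefore have
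\begin{align*}
\|\mathcal N(v)-\mathcal N(\tilde v)\|_{2j-C_0}\le\big(\|v\|_{2,j}+\|\tilde v\|_{2,j}\big)\,\|v-\tilde v\|_{2,j}
\end{align*}
whenever $j\ge1$ and $\|v\|_{2,j},\|\tilde v\|_{2,j}\le1$.

Choose an integer $k\ge3C_0+1$, set $K=k+1$, and take $\sigma(0)$ large. Then $\|\cF(0)\|_k\le\frac12$. By Proposition \ref{p:lin}, the map
\begin{align*}
h\mapsto-\cF(0)-\mathcal N(\cS h)
\end{align*}
is a contraction of $\{\|h\|_k\le1\}$, since $2(k-C_0)-C_0\ge k+1$. If $h$ is the fixed point, then $v=\cS h$ has $\cF(v)=0$ and $\|v\|_{2,1}\le1$. By parabolic regularity, we get a smooth solution $\gamma_\tau$, $\tau\ge0$, of \eqref{e:flow}. Let $M_t$ be the MCF from Lemma \ref{l:red}.

The curve $\gamma_\tau$ is a graph with $|\varphi|_{C^2}\lesssim\lambda$ over the closed zigzag. The zigzag has a tubular neighborhood of definite width in the $(p,\alpha)$ cylinder, so $\gamma_\tau$ is simple. Since $\lambda\ll s$ by \eqref{e:region}, the ratios $X_j/X_1$ have positive real part. Thus each $M_t$ is an embedded torus by Lemma \ref{l:emb}.

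If $\tau_i\to\infty$ and $s(\tau_i)\to s$, then $\gamma_{\tau_i}$ converges to $\Gamma_s$ away from the poles. The part of $\gamma_{\tau_i}$ within distance $r$ of the poles has weighted length at most $Cr^5$. Since $\dot s\to0$, the same holds at the times $\tau_i+\tau$ for bounded $\tau$. Hence, the corresponding blowdown of $M_t$ is $\Sigma_s$. By (1) in Proposition \ref{p:path}, the blowdowns are exactly the $\Sigma_s$ with $s_-\le s\le s_+$.

Finally, $M_t/\sqrt{-t}$ lies in a fixed sphere and its area converges as $t\to-\infty$. Thus every Gaussian density ratio of $M_t$, with any center, tends to the same number $F(\Sigma_s)$. By Huisken's monotonicity formula, \cite{H}, the entropy of each $M_t$ is at most this number.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:mult} and \ref{c:eff}]
Corollary \ref{c:mult} follows from Theorem \ref{t:main} with $s_-=0$ and Lemma \ref{l:emb}. For Corollary \ref{c:eff}, choose times $t_i'<t_i''\to-\infty$ along which $M_t/\sqrt{-t}$ converges to $\Sigma_{s_-}$ and $\Sigma_{s_+}$, respectively. Rescale the flow on $[t_i',t_i'']$ so that $t_i'$ becomes $-1$. The function $F(M_t/\sqrt{-t})$ is monotone and has a finite limit at $-\infty$, so its variation on these intervals tends to zero.
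\end{proof}

\end{document}
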